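\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cl}{\operatorname{Cl}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}

\title{On the singularities of robustly transitive attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every dimension, which linear parts can occur together at the singularities of a $C^1$ robustly transitive attractor. First we prove that there is an integer $k$ such that the eigenvalues of each singularity, ordered by decreasing real part, satisfy
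$\re\lambda_{k+2}<\re\lambda_{k+1}<0<\lambda_1+\cdots+\lambda_{k+1}$.
Next we prove that every finite family of matrices with this property is realized in such an attractor. It follows that every closed manifold of dimension at least four carries robustly transitive attractors with singularities of different indices, with saddle-foci, and with nonhyperbolic singularities. In particular, robustly transitive attractors which are not sectional-hyperbolic exist in dimension four. This answers a question of Arbieto, Britto, Morales and Rego.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
A basic task in the theory of flows is to describe the pieces of the dynamics which remain indecomposable after every small perturbation. Hyperbolic attractors are such pieces. So is the geometric Lorenz attractor, where regular orbits accumulate on an equilibrium. Morales, Pacifico and Pujals \cite{mpp} proved that the Lorenz picture is forced in dimension three. In particular, the singularities of a robustly transitive attractor there are hyperbolic, have index two, and have real eigenvalues with $\lambda_3<\lambda_2<0<\lambda_1+\lambda_2$.

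The search for a counterpart in higher dimensions led to {\em sectional-hyperbolicity} and to the study of {\em star flows} \cite{lgw}, \cite{mm}, \cite{zgw}, \cite{sgw}. If the singularities of a robustly transitive set are hyperbolic and the nearby periodic orbits robustly have a single index, then the singularities have a common index too \cite{zgw}. This is what happens in the multidimensional Lorenz attractors \cite{bpv}. Bautista and Morales \cite{bm} showed that a chain recurrent class of a star flow can nevertheless contain singularities of different indices. They pointed out that robust transitivity is what separates the situation of \cite{zgw} from theirs. The same coexistence was later obtained robustly in dimension five \cite{dl1}, \cite{bdl}.

Outside the star flows there are two well-known examples in dimension four. The attractor of Turaev and Shilnikov \cite{ts} contains a saddle-focus, and that of Bonatti, Li and Yang \cite{bly} contains singularities of different indices. In all these examples the property which is shown to persist is {\em chain} transitivity. Recently Arbieto, Britto, Morales and Rego \cite{abmr} constructed robustly transitive singular attractors which are not sectional-hyperbolic in dimension at least five, and left dimension four open. To our knowledge, no robustly transitive set with singularities of different indices was known in any dimension.

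Here we solve the underlying problem for attractors. We give a condition on the eigenvalues which is necessary and sufficient for a family of singularities to lie in one robustly transitive attractor. In dimension three it is the condition of \cite{mpp}. From dimension four on it allows different indices, complex leading eigenvalues, and even nonhyperbolic singularities.

The proof of necessity follows the scheme of \cite{mpp}, \cite{lgw} and \cite{bdp}, and is close in spirit to the volume hyperbolicity theorem of da Luz \cite{dl2}. The main part of the paper is the converse. We insert singularities in a suspended hyperbolic attractor, an idea used in \cite{bpv} and \cite{bm}. Orbits passing near our singularities can be contracted, by an unbounded amount, in directions which were unstable. We overcome this with a volume estimate showing that almost every orbit spends little time there. The use of volume to get past a region without expansion goes back to \cite{bv} and \cite{abv}.

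\section{Statement of the results}

\noindent
Throughout, $M$ is a closed manifold of dimension $n\geq3$. A {\em flow} is a $C^1$ vector field $X$ on $M$, and $X_s$ denotes its time-$s$ map. Closeness of flows refers to the $C^1$ topology. The {\em index} of a singularity $\sigma$ is the number of eigenvalues of $DX(\sigma)$ with negative real part. Its {\em stable manifold} $W^s(\sigma)$ is the invariant manifold tangent to the corresponding generalized eigenspaces.

A compact invariant set is {\em transitive} if it is the $\omega$-limit set of one of its points, and {\em nontrivial} if it is not a single orbit. The {\em homoclinic class} of a hyperbolic periodic orbit is the closure of its transverse homoclinic points. It is transitive by the Birkhoff--Smale theorem.

We call $\Lambda$ a {\em robustly transitive attractor} of $X$ if it has a compact neighborhood $U$ such that $X_s(U)\subset\Int U$ for all large $s$, $\Lambda=\Lambda_X$, and
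$$
\Lambda_Y=\bigcap_{s\in\R}Y_s(U)
$$
is nontrivial and transitive for every flow $Y$ close to $X$. Then $\Lambda_Y$ is a robustly transitive attractor of $Y$. It contains the unstable manifolds of its singularities and periodic orbits, and $U$ contains no sink or source of $Y$.

\begin{defi}
Let $1\leq k\leq n-2$. A real $n\times n$ matrix is {\em $k$-Lorenz-like} if its eigenvalues $\lambda_1,\dots,\lambda_n$, repeated with multiplicity and ordered by decreasing real part, satisfy
$$
\re\lambda_{k+2}<\re\lambda_{k+1}<0<\lambda_1+\cdots+\lambda_{k+1}.
$$
A singularity is {\em $k$-Lorenz-like} if its linear part is.
\end{defi}

Our first result says that this condition is necessary.

\begin{theorem}
\label{thA}
For every robustly transitive attractor there is $k$ such that all its singularities are $k$-Lorenz-like.
\end{theorem}

Our main result says that there is no other restriction.

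\begin{theorem}
\label{thB}
Let $A_1,\dots,A_m$ be $k$-Lorenz-like $n\times n$ matrices. Then there are a closed $n$-manifold $M$ and a $C^\infty$ flow $X$ on $M$ with a robustly transitive attractor containing distinct singularities $\sigma_1,\dots,\sigma_m$ such that $DX(\sigma_i)$ is similar to $A_i$. Moreover:
\begin{itemize}
\item $\Lambda_Y$ is a homoclinic class for every $Y$ close to $X$;
\item in a chart at $\sigma_i$, the germ of $X$ can be any $C^\infty$ germ with linear part $A_i$;
\item if $k=2$, then $M$ can be any closed $n$-manifold.
\end{itemize}
\end{theorem}

The two theorems together give the following characterization.

\begin{corollary}
Finitely many $n\times n$ matrices are the linear parts of singularities of one robustly transitive attractor, on some closed $n$-manifold, if and only if they are all $k$-Lorenz-like for the same $k$.
\end{corollary}

For $n\geq4$ the following spectra are $2$-Lorenz-like, the omitted eigenvalues being equal to $-2$:
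$$
(3,-1,-1,\dots),\qquad (1,1,-1,\dots),\qquad (3,-1\pm i,\dots),\qquad (2,0,-1,\dots).
$$
The first two have indices $n-1$ and $n-2$. By Lemma 3.5 in \cite{bm}, the singularities of a nontrivial transitive set which is sectional-hyperbolic for $X$ or $-X$ have a common index. We obtain the next result.

\begin{corollary}
\label{c1}
Every closed manifold of dimension $n\geq4$ carries a robustly transitive attractor containing hyperbolic singularities of different indices. Neither this attractor nor its continuations are positively or negatively sectional-hyperbolic.
\end{corollary}

This answers the question in \cite{abmr}, and shows that the hypothesis on periodic orbits in \cite{zgw} cannot be dropped. The last two spectra, with linear germs, give the following.

\begin{corollary}
Every closed manifold of dimension $n\geq4$ carries a robustly transitive attractor containing a saddle-focus and a whole arc of singularities.
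\end{corollary}

Both corollaries fail for $n=3$ by Theorem \ref{thA}. Finally, for $1\leq u\leq n-2$ consider the spectrum formed by $n$ with multiplicity $u$, by $-1$ with multiplicity $n-1-u$, and by $-2$. It is $(n-2)$-Lorenz-like. Thus we can list the possible indices.

\begin{corollary}
The singularities of a robustly transitive attractor in dimension $n$ have indices in $\{2,\dots,n-1\}$. On some closed $n$-manifold there is a robustly transitive attractor containing hyperbolic singularities of all these indices.
\end{corollary}

The attractor in Theorem \ref{thB} may contain auxiliary singularities besides the prescribed ones. We do not treat robustly transitive sets of saddle type.

\section{Proof of Theorem \ref{thA}}

\noindent
Recall that the {\em linear Poincar\'e flow} is the action of $DX_s$ on the quotient of $TM$ by the flow direction. We use three known results.

\medskip\noindent
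(I) {\em The connecting lemma} (\cite{h}, in the uniform version \cite{w}). Let $x$ be a regular nonperiodic point of $X$ and $\mathcal V$ a neighborhood of $X$. There are $T,\delta_0>0$, $\rho\in(0,1)$ and a neighborhood $\mathcal V_1$ of $X$ with the following property. Let $X'\in\mathcal V_1$ and $\delta<\delta_0$, and let $a,b$ lie outside the tube $\bigcup_{0\leq s\leq T}B(X'_s(x),\delta)$. If the forward $X'$-orbit of $a$ and the backward $X'$-orbit of $b$ meet $B(x,\rho\delta)$, then $b$ is on the forward orbit of $a$ for some flow in $\mathcal V$ equal to $X'$ outside the tube.

\medskip\noindent
(II) {\em The dichotomy of} \cite{bgv}. Given a dimension, a bound $K$ and $\epsilon>0$, there are $l$ and $n_0$ with the following property. Consider a periodic sequence of matrices of period at least $n_0$, bounded by $K$ together with their inverses. Either it has a dominated splitting with domination time $l$, or it has an $\epsilon$-perturbation whose product over the period has all eigenvalues of equal modulus. By Franks' lemma for flows (see the appendix of \cite{bgv}), small perturbations of the linear Poincar\'e flow over a periodic orbit are realized by small perturbations of the flow.

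\medskip\noindent
(III) {\em Domination at a singularity} (\cite{lgw}, as stated in Section 2 of \cite{clyz}). Let $\sigma$ be a hyperbolic singularity of index $\nu$. Let $K$ be a compact invariant set of lines in $T_\sigma M$ containing a line of $E^u_\sigma$. Suppose that the flow induced on the quotients $T_\sigma M/L$, $L\in K$, has a dominated splitting $N^-\oplus N^+$ with $0<\dim N^-<\nu$. Then there is a dominated splitting $E^s_\sigma=E^{ss}\oplus E^{cs}$ with $\dim E^{ss}=\dim N^-$. Moreover, no line of $K$ is spanned by $\xi+\xi'$ with $0\neq\xi\in E^{ss}$ and $0\neq\xi'\in E^u_\sigma$.

\begin{proof}[Proof of Theorem \ref{thA}]
As $k$ takes finitely many values, it suffices to find one $k$ for finitely many given singularities $\sigma_1,\dots,\sigma_m$ of the attractor. Let $A_i=DX(\sigma_i)$. Let $P^0_i$ and $P^-_i$ be the spectral projections of $A_i$ for the eigenvalues with zero and negative real part. After a small perturbation, $X$ is linear in a chart at $\sigma_i$ with matrix
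$$
A_i'=A_i+\epsilon P_i^0-2n\epsilon P_i^-,
$$
where $\epsilon>0$ is small. Each $\sigma_i$ is now hyperbolic, hence a saddle. Let $\nu_i$ be its index. It is enough to find $k$ such that every $A_i'$ satisfies
\begin{equation}
\label{weak}
\re\lambda_{k+2}<\re\lambda_{k+1}<0\leq\lambda_1+\cdots+\lambda_{k+1}.
\end{equation}
Indeed, passing back from $A_i'$ to $A_i$ keeps the first two inequalities and strictly increases the sum.

Let $E_i^{top}$ be the sum of the generalized eigenspaces of $A_i'$ with largest real part. By further small perturbations we create a cycle of orbits from $\sigma_i$ to $\sigma_{i+1}$ (indices mod $m$), each leaving $\sigma_i$ inside $E_i^{top}$. To do so, take $x^u\in E_i^{top}\setminus\{0\}$ in the chart, and a regular point $x^s$ of the attractor in the local stable manifold of $\sigma_{i+1}$. Both lie in the attractor, so a dense orbit goes from arbitrarily near $x^u$ to arbitrarily near $x^s$. If $x^u,x^s$ are not already on one orbit, apply (I) at $x^s$ and then at $x^u$. Use tubes so thin that they avoid each other, the singularities, the backward orbit of $X_{-1}(x^u)$ and the connections already built. The attractor is still transitive after this, so we can go on to the next $i$. We keep the name $X$ for the resulting flow, and shrink the linear charts.

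Let $x^s_i,x^u_i$ be points of the incoming and outgoing connections in the chart at $\sigma_i$. For large $t_i$ consider the orbit arc from $x_i^s+e^{-t_iA_i'}x_i^u$ to $e^{t_iA_i'}x^s_i+x_i^u$. Its ends tend to $x_i^s$ and $x_i^u$ as $t_i\to\infty$. So small perturbations in fixed flow boxes along the connections join these $m$ arcs into a periodic orbit.

Fix $j$, and let all the $t_i$ tend to infinity with $t_i/t_j\to0$ for $i\neq j$. We get periodic orbits $\gamma_q\subset U$ of flows converging to $X$, whose invariant probabilities converge to the Dirac measure at $\sigma_j$. Let $K_i$ be the set of limits at $\sigma_i$ of their tangent lines. It is compact and invariant. It contains a line spanned by $\xi+\xi'$ with $0\neq\xi\in E^s_{\sigma_i}$ and $0\neq\xi'\in E_i^{top}$: look at the moment when the stable and unstable parts of the velocity have equal length. Hence it also contains lines of $E^s_{\sigma_i}$ and of $E^u_{\sigma_i}$.

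Pass to a subsequence over which the linear Poincar\'e flows have a uniformly dominated splitting $N^-\oplus N^+$ with $k_j=\dim N^+\geq1$ as small as possible. We allow $N^-=0$. By minimality and (II), perturbations of size tending to zero make all the eigenvalues on $N^+$ equal in modulus. If $N^-=0$, we get sinks or sources in $U$, which is impossible. So $N^-\neq0$. Similarly, if $\pi_q$ is the period of $\gamma_q$ and $J_q$ is the absolute determinant of its Poincar\'e map on $N^+$, then
$$
\liminf_{q\to\infty}\pi_q^{-1}\log J_q\geq0.
$$
Otherwise the perturbed eigenvalues on $N^+$ have modulus less than one, those on $N^-$ do too by domination, and we get a sink.

Now $J_q$ is the Jacobian of the tangent flow on the $(k_j+1)$-plane spanned by $N^+$ and the flow direction. The sum of the $k_j+1$ largest Lyapunov exponents is upper semicontinuous. Therefore
\begin{equation}
\label{sum}
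\re(\lambda_1+\cdots+\lambda_{k_j+1})\geq0\quad\mbox{ for }A_j'.
\end{equation}

The splitting passes to the limit over every $K_i$. If $\dim N^-\geq\nu_i$, then $k_j<n-\nu_i$ and (III) applies to $-X$. It gives a strong unstable space, necessarily containing $E_i^{top}$, and it excludes from $K_i$ the line found above. Hence $\dim N^-<\nu_i$, and (III) applied to $X$ gives
$$
\re\lambda_{k_j+2}<\re\lambda_{k_j+1}<0\quad\mbox{ for every }A_i'.
$$
Take $k=\min_jk_j$. The first two inequalities in \eqref{weak} hold for all $i$. The last one follows from \eqref{sum}, since we only delete terms with negative real part.
\end{proof}

\section{Proof of Theorem \ref{thB}}

\noindent
Put $d=n-k-1$. Up to similarity, $A_i=A_i^{cu}\oplus A_i^{ss}$, where $A_i^{cu}$ has the eigenvalues $\lambda_1,\dots,\lambda_{k+1}$ of $A_i$. Fix $\eta>0$ such that $\re\lambda_{k+1}-\re\lambda_{k+2}>4\eta$ for every $A_i$.

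We first build a plug containing the matrices $A_i^{cu}$. We insert a thin copy of it in the suspension of a hyperbolic attractor with $k$ unstable directions. Then we show, for all nearby flows, that the unstable manifold of a certain periodic orbit is dense in the attractor and has a dense set of transverse homoclinic points. In what follows, chain transitivity of a set refers to chains inside that set.

\medskip\noindent
{\em The plug.} We write the points of $\R^{k+1}$ as $w=(t,v)$ with $v\in\R^k$.

\begin{lemma}
\label{plug}
There is a $C^1$ vector field $Z$ on $\R^{k+1}$ with these properties.
\begin{enumerate}
\item $Z=\partial_t$ outside the ball $|w|<1/100$.
\item $Z$ has finitely many zeros, $\dv Z>0$ at each of them, and every compact invariant chain transitive set is a zero.
\item Each zero which is not a hyperbolic source has a point with $t=-1/4$ in its stable manifold.
\item There are distinct zeros $w_1,\dots,w_m$ such that $DZ(w_i)$ is similar to $A_i^{cu}$ and $\langle DZ(w_i)\xi,\xi\rangle\geq(\re\lambda_{k+1}(A_i)-\eta)|\xi|^2$ for all $\xi$.
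\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat one matrix $A=A_i^{cu}$ inside an arbitrarily small ball, and then to use $m$ balls with disjoint projections to the $v$-space. The index $\nu$ of $A$ satisfies $1\leq\nu\leq k$. Let $P$ be the spectral projection of $A$ for the eigenvalues with zero real part. Then $A+P$ is hyperbolic. Take coordinates $\xi=(\xi^-,\xi^+)$ along its stable and unstable spaces in which $|\xi^+|^2-|\xi^-|^2$ has positive derivative along $(A+P)\xi$ for $\xi\neq0$.

The birth of a cancelling pair of critical points \cite[\S\S5, 8]{mi} provides a function $h$ and a vector field $Z$, equal to $t$ and $\partial_t$ outside the ball, with the following properties. The function $h$ has exactly two critical points $w',w''$, of Morse indices $\nu-1$ and $\nu$, and $Zh>0$ elsewhere. In Morse charts $h$ is a constant plus $|\xi^+|^2-|\xi^-|^2$, and $Z$ is a positive multiple of $(-\xi^-,\xi^+)$. Exactly one orbit goes from $w'$ to $w''$.

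Using cutoffs, replace $Z$ by $(A+P)\xi$ near $w''$ and by $(-\xi^-,(k+1)\xi^+)$ near $w'$. This keeps the inequality $Zh>0$, the local invariant manifolds and the number of connecting orbits. Both divergences are positive. The stable manifold of $w''$ contains at least two regular orbits, so one of them comes from $t=-\infty$. The same holds for $w'$, unless $\nu=1$ and $w'$ is a source. Thus (1)--(3) hold.

If $P\neq0$, fix a ball $\mathcal O$ around $w''$ where $Z$ is linear. In a much smaller ball replace $Z$ by $A\xi+\psi(\xi)P\xi$. Here $\psi$ is smooth and positive off $0$, equals $1$ outside the smaller ball, and equals $|\xi|^\alpha$ near $0$, with $\alpha=1/(k+1)$. The new field is $C^1$ and has linear part $A$. In $\mathcal O$ the stable and unstable components of $\xi$ (for $A$) still evolve linearly. The central one is $e^{I(s)}e^{sA}P\xi(0)$, where $I'=\psi$. If $P\xi(0)\neq0$, then while the orbit stays in $\mathcal O$ we have
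$$
I'\geq c(1+s)^{-k\alpha}e^{\alpha I}
$$
for some $c>0$. Since $k\alpha<1$, such an orbit leaves $\mathcal O$. So $w''$ is the only complete orbit in $\mathcal O$, and its stable manifold has not changed.

Outside the smaller ball $h$ still increases. An orbit going from this ball to $\partial\mathcal O$ gains a definite amount of $h$, which we can make larger than the oscillation of $h$ on the ball. So it never returns. This gives (2) and (3) again.

Finally, the inequality in (4) holds in a suitable basis. It becomes true for the Euclidean norm after conjugating $Z$ by a diffeomorphism supported near $w''$.
\end{proof}

Let $Q=\{|t|\leq1/4,\ |v|\leq2\}$ and $\mathfrak m(w)=\min_{|\xi|=1}\langle DZ(w)\xi,\xi\rangle$. Choose bases in which $\langle A_i^{ss}\zeta,\zeta\rangle\leq(\re\lambda_{k+2}(A_i)+\eta)|\zeta|^2$. There is a smooth $d\times d$ matrix function $S$, supported in $\{|t|<1/3,\ |v|<3\}$, such that $S(w_i)=A_i^{ss}$, $\langle S(w)\zeta,\zeta\rangle\leq0$ everywhere, and
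\begin{equation}
\label{dom}
\langle S(w)\zeta,\zeta\rangle\leq(\min\{\mathfrak m(w),0\}-\eta)|\zeta|^2\quad\mbox{ for }w\in Q.
\end{equation}
Indeed, \eqref{dom} is a convex condition. It holds for $A_i^{ss}$ near $w_i$, and for a large negative multiple of the identity on all of $Q$.

\medskip\noindent
{\em The hyperbolic attractor.} Let $L\in GL(k+1,\Z)$ have one eigenvalue $\mu\in(0,1)$ and $k$ eigenvalues of modulus greater than one. An example is the inverse square of the companion matrix of the Pisot polynomial $x^{k+1}-x^k-\cdots-1$. Take linear coordinates $(y,z_1)\in\R^k\times\R$ in which
$$
L(y,z_1)=(By,\mu z_1),\qquad |By|\geq\beta|y|,\qquad\beta>1.
$$
We call the $z_1$-direction {\em vertical}. Vertical lines inject in $\T^{k+1}$, and vertical half-lines are dense there.

We make the derived-from-Anosov modification of \cite{sm}. Fix small $a,b>0$ and $a'\in(a/\beta,a)$. Take a smooth function $0\leq\chi(y)\leq1$, equal to $1$ for $|y|\leq a'$ and supported in $|y|<a$. Take a smooth odd function $\kappa$ with small support such that $\kappa'>-\mu$, $\kappa'\leq0$ on $[b,\infty)$, and $\mu z_1+\kappa(z_1)>z_1$ on $(0,b]$. Define a diffeomorphism $f$ of $\T^{k+1}$ by
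$$
f(y,z_1)=(By,\mu z_1+\chi(y)\kappa(z_1))
$$
near the origin, and by $f=L$ elsewhere. Put $O=\{|y|<a,\ |z_1|<b\}$ and $V_0=\T^{k+1}\setminus O$. We record four properties.

\begin{itemize}
\item[(B1)] We have $f^{-1}(\cl O)\subset O$, so $f(V_0)\subset\Int V_0$. The vertical derivative of $f$ is at most $\mu$ on $V_0$.
\item[(B2)] There is a hyperbolic fixed point $p=(0,b_1)$ with $b_1>b$, near the origin. The disk $D=\{|y|\leq\beta a'\}\times\{b_1\}$ lies in $W^u(p)$, and $f^{-1}(D)\subset\{|y|\leq a'\}\times\{b_1\}$.
\item[(B3)] The components of the intersections of $V_0$ with vertical lines are segments of length at most some $\ell$. Each starts at a point $(y,b)$ with $|y|<a$, and so crosses $D$ at $(y,b_1)$.
\item[(B4)] The half-line $\{0\}\times[b,\infty)$ lies in $W^s(p)$.
\end{itemize}

To see (B4), note that $f$ acts on the half-line by an increasing map at bounded distance from $z_1\mapsto\mu z_1$. The fixed points of $f$ in $O$ have $y=0$, and the half-line never returns to this segment of $O$. So all its fixed points lie in $V_0$ and are attracting along it. Hence $p$ is the only one.

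Choose $y_*$ with $a'<|y_*|<a$ such that the vertical line through $(y_*,b)$ is not periodic under $L$ and misses the lateral boundary of $O$. Almost every choice will do. Let $J$ be the segment of (B3) starting at $(y_*,b)$. For small $r>0$, the set $\{|y-y_*|\leq3r\}\times J$ is embedded in $\T^{k+1}$, is a union of segments of (B3), and misses $f^{-1}(D)$.

Now add a factor $\R^{d-1}$ with coordinate $z'$, on which $f$ acts as $z'\mapsto\theta z'$. Write $z=(z_1,z')\in\R^d$, and call all $z$-directions vertical. Let $\D\subset\R^d$ be the closed ball having $J\times\{0\}$ as a diameter. Let $V$ be obtained from $V_0\times\{|z'|\leq\ell\}$ by replacing, for $|y-y_*|<3r$, the cylinder over $J$ by $\D$. We call $\{|y-y_*|<3r\}\times\D$ the {\em column}. By (B1) we can fix $\theta\in(0,\mu]$, independent of $r$, such that $f(V)\subset\Int V$.

The components of the intersections of $V$ with vertical $d$-planes will be called {\em fibers}. They are convex, and each one crosses $D$ at a point with $|y|<a$.

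\medskip\noindent
{\em The flow.} Consider the suspension of $f$, with vector field $\partial_t$, where $t\in[-1/2,1/2]$ and $(x,1/2)\sim(f(x),-1/2)$. Let $\Sigma=\{t=-1/2\}$ and $U^+=V\times[-1/2,1/2]$. Over the column use the coordinates
$$
w=(t,v),\qquad v=(y-y_*)/r,\qquad \zeta=z-(\mbox{center of }\D).
$$
Define
$$
X=(Z(w),S(w)\zeta)
$$
for $|v|<3$ and $\zeta$ in a small neighborhood of $\D$. Cut this off so that $X=\partial_t$ away from the column. The orbit of $p$ is a hyperbolic periodic orbit of $X$, and $D\subset W^u(p)$ still holds. We write $p_Y$ for its continuation.

The set $U^+$ is forward invariant. For each source of $Z$ choose a small open ball around it, on whose boundary $Z$ points outward. Remove from $U^+$ the products of these balls with $\D$, and call the result $U$. This is a compact forward invariant set. Its maximal invariant set lies in $\Int U$, by $f(V)\subset\Int V$ and \eqref{dom}. Hence $X_s(U)\subset\Int U$ for large $s$. The points $\sigma_i=(w_i,0)$ are singularities in $U$, and $DX(\sigma_i)$ is similar to $A_i$.

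From now on $c,C$ denote positive constants independent of $r$ and of the flow $Y$, while $C_r$ may depend on $r$. The symbol $o(1)$ denotes a quantity tending to zero as $Y\to X$, all the other choices being fixed.

\medskip\noindent
{\em Crossing the plug.} On the box $\B=Q\times\D$ the field $X$, written in the coordinates $(w,\zeta)$, does not depend on $r$. Call $\{t=-1/4,\ |v|\leq7/4\}\times\D$ the {\em entrance}. If $Y$ is close to $X$, an orbit starting in the entrance stays in $\B$ until it leaves through $t=1/4$, after a time $\tau\in(0,\infty]$.

\begin{lemma}
\label{box}
There are $c,C,\Gamma_0>0$ with the following property. Fix $\Gamma_1\geq\Gamma_0$ and let $Y$ be close enough to $X$. Let $G$ be the graph, contained in the entrance, of a $\Gamma_1$-Lipschitz $C^1$ function $v\mapsto\zeta$ defined on an open set. Then:
\begin{enumerate}
\item[(a)] $\tau<\infty$ almost everywhere on $G$, and the exit points form the graph of a $(\Gamma_1+C)$-Lipschitz $C^1$ function. The induced map $\Phi$ on the $v$-coordinate is injective.
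\item[(b)] $\log|\det D\Phi|\geq c\tau-C$.
\item[(c)] If $G$ covers the ball $B(v,\rho)$ and $\tau=\tau(v)<\infty$, then the image of $\Phi$ contains $B(\Phi(v),e^{-C(\tau+1)}\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\delta w,\delta\zeta)$ be the difference of two orbit arcs of $Y$ in $\B$, and call $\varsigma=|\delta\zeta|/|\delta w|$ its {\em slope}. By \eqref{dom} and the continuity of $DZ$, there is $\delta_0>0$ such that for $|\delta w|\leq\delta_0$ we have
$$
|\delta w|'\geq(\mathfrak m(w)-\eta/4)|\delta w|-o(1)|\delta\zeta|,\qquad
|\delta\zeta|'\leq(\mathfrak m(w)-\eta/2)|\delta\zeta|+C|\delta w|.
$$
So $\varsigma'\leq-\eta\varsigma/4+C+o(1)\varsigma^2$. Take $\Gamma_0$ larger than $8C/\eta$, $\diam\D/\delta_0$ and $11\diam\D$. For any fixed $\Gamma_2\geq\Gamma_0$, the inequality $\varsigma\leq\Gamma_2$ is then preserved in forward time. While it holds, $\log|\delta w|$ changes at a rate at most $C$.

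Take $x,x'\in G$ and $0\leq u\leq\tau(x')$, and consider the pair $x,Y_u(x')$. If $u\leq1/10$, the arc from $x'$ lies where $Z=\partial_t$. Then the pair has slope at most $\Gamma_1+C$, and $|\delta w|\geq c(u+|v-v'|)$. If $u>1/10$, then $|\delta w|\geq1/11$ and the slope is at most $\Gamma_0$. In both cases we can follow the pair forward. We conclude that any two points
$$
Y_s(x),\ Y_{s'}(x'),\qquad 0\leq s\leq s',\quad s\leq\tau(x),\quad s'\leq\tau(x'),
$$
have slope at most $\Gamma_1+C$, and have different $w$-coordinates unless $(x,s)=(x',s')$. Moreover,
\begin{equation}
\label{low}
|\Phi(v)-\Phi(v')|\geq ce^{-C\min\{\tau(v),\tau(v')\}}|v-v'|.
\end{equation}

Thus the forward orbit of $G$ in $\B$ is a graph of bounded slope over the $w$-space. By Liouville's formula, the injective map $(v,s)\mapsto w(Y_s(v,G(v)))$ has logarithmic Jacobian
$$
\int_0^s\dv Z+o(1)(s+1).
$$
By Lemma \ref{plug}(2), all invariant probabilities of $Z$ in $Q$ are carried by the zeros. So there is $T$ such that the average of $\dv Z$ is at least a fixed positive number on every $Z$-orbit arc of length $T$ in $Q$. By compactness the same holds for arcs of $Y$ in $\B$. Hence the logarithmic Jacobian is at least $cs-C$.

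Since $Q$ has finite volume, $\tau<\infty$ almost everywhere, and (a) follows. The $t$-component of $Y$ is $1+o(1)$ at the entrance and at the exit, so (b) follows by taking $s=\tau$.

For (c), let $\rho'=e^{-C(\tau+1)}\rho$ with $C$ large. The orbits starting over the closed ball $B(v,\rho')$ stay $1/100$-close in $w$ to the orbit of $v$ until one of the two exits. So $\Phi$ is defined on this ball. Now use \eqref{low} and invariance of domain, and enlarge $C$.
\end{proof}

\medskip\noindent
{\em The return map.} We lift to the universal cover $\R^k\times\R^d$ of $\Sigma$. There $f(y,z)$ has first coordinate $By$, and its $z_1$-coordinate is at bounded distance from $\mu z_1$. By (B1) and (B2), the unstable manifold of $p$ for $f$ is the graph of a bounded Lipschitz function on $\R^k$, and it lies in $f(V)$.

Let $\cS$ be the union of the fibers which meet this graph. It has exactly one fiber over each $y$. We have $f(\cS)\subset\cS$, and $|z|\leq C_1$ on $\cS$ with $C_1$ independent of $r$. For small $\epsilon_1>0$, the $2\epsilon_1$-neighborhood of $f(\cS)$ lies in $\cS$. Indeed, a point of this neighborhood can be joined to the graph by a vertical path which stays close to the compact set $f(V)\subset\Int V$. Let $\cS'$ be the $\epsilon_1$-neighborhood of $f(\cS)$.

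Each lift of the column is contained in $\cS$ or disjoint from it. Let $\cC\subset\R^k$ be the set of $y$-coordinates of the axes of those contained in $\cS$. We call these points {\em centers}; they do not depend on $r$. For every $N$ there is $\delta_N>0$ such that
\begin{equation}
\label{sep}
|B^jy-y'|\geq\delta_N\quad\mbox{ if }y,y'\in\cC,\ 0\leq j\leq N\mbox{ and }(j,y)\neq(0,y').
\end{equation}
Indeed, $B^jy-y'$ is $B^jy_*-y_*$ plus the $y$-coordinate of a lattice vector with bounded $z_1$-coordinate. Such expressions form a locally finite set. For $j\geq1$ they do not vanish, since the line through $J$ is not periodic.

Let $R$ be the lifted return map of $Y$ to $\Sigma$. For $Y$ close to $X$, it sends the part of $\cS'$ where it is defined into $\cS'$. A point $y$ is a {\em visit} if it is at distance at most $r$ from $\cC$. For a point of $\cS'$ over a visit, $\tau$ denotes the time it spends in $\B$. At other points we put $\tau=0$. Given $\Gamma$, a subset of $\cS'$ is {\em admissible} if it is the graph of a $\Gamma$-Lipschitz $C^1$ function $y\mapsto z$ defined on an open set. Fix $\beta'\in(1,\beta)$.

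\begin{lemma}
\label{ret}
For every small $r$ there is $\Gamma$ such that the following holds for $Y$ close to $X$. If $G$ is admissible, then $R$ is defined almost everywhere on $G$, and $R(G)$ is admissible. The induced map $F$ on the $y$-coordinate is injective and satisfies:
\begin{enumerate}
\item[(a)] $|F(y)-By|\leq Cr$.
\item[(b)] $\log|\det DF(y)|-\log|\det B|$ is at least $c\tau-C$ at visits, and is $o(1)$ elsewhere.
\item[(c)] Suppose that $G$ covers $B(y,\rho)$. If this ball is at distance at least $r/10$ from $\cC$, then $R(G)$ covers $B(F(y),\beta'\rho)$. If $y$ is a visit, $\tau<\infty$ and $\rho\leq r/2$, then $R(G)$ covers $B(F(y),e^{-C(\tau+1)}\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a passage between two levels of $t$ which avoids $\{|w|<1/100\}$. For $X$ it has the form $(y,z)\mapsto(y,g(y,z))$, with $\|\partial_zg\|\leq1$ and $\|\partial_yg\|\leq C_r$. If it is followed by $f$, it has the form $(By,g(y,z))$ with $\|\partial_zg\|\leq\mu$. For $Y$ these maps are $o(1)$-close in the $C^1$ topology.

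Take two distinct points of $G$ at which $R$ is defined. We show that their images satisfy $|\delta z|\leq\Gamma|\delta y|$ with $\delta y\neq0$. Put $\delta_*=\min\{\epsilon_1,r/10\}$. There are three cases.

Suppose that both points are within $3r/2$ of the same center. Then they lie in one column, and $R$ is the composition of a passage to the entrance, the crossing of $\B$, and a passage followed by $f$. By Lemma \ref{box}(a), the slope $|\delta z|/|\delta y|$ of the images is at most $(\mu\Gamma+C_r)/\beta'$.

Suppose that they are not, and that $|\delta y|<\delta_*$. Then they are joined in $\cS$ by a horizontal segment followed by a vertical one, both at distance more than $r/2$ from the centers. The mean value inequality gives the same bound for the slope.

In the remaining case $|\delta y|\geq\delta_*$. Before $f$ is applied, a point within $r/10$ of a center stays within $r/5$ of it, and the $y$-coordinate of any other point moves by $o(1)$. So the images have $|\delta y|\geq\delta_*/2$, and their slope is at most $4C_1/\delta_*$.

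All three bounds are at most $\Gamma$ if $\Gamma$ is large. So $R(G)$ is admissible and $F$ is injective. The description just given also proves (a). At distance at least $r/10$ from $\cC$ we have $DF=B+o(1)$. This and Lemma \ref{box} prove the other assertions.
\end{proof}

\medskip\noindent
{\em Density of homoclinic points.} The next lemma fixes the size of the plug.

\begin{lemma}
\label{hom}
If $r$ is small enough, then for every $Y$ close to $X$ the transverse homoclinic points of $p_Y$ are dense in $W^u(p_Y)$.
\end{lemma}

\begin{proof}
Choose $N_0$ with $(\beta')^{N_0}\geq8$, and then $\delta>0$ much smaller than $\delta_{N_0}\|B\|^{-2N_0}$. The half-line in (B4) is dense. So there is $H>b_1$ such that, for every $y\in\R^k$, some lattice translate of
$$
W=\{0\}\times[b,H]\times\{|z'|\leq2\ell\}
$$
lies over a point of $B(y,\delta/2)$ and contains in its interior all the values of $z$ which occur in $\cS$. The set $W$ is forward invariant under $f$, and it misses the column if $r$ is small. Hence it lies in the stable manifold of $p$ for $X$.

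Below we also choose a large integer $N$ and a small $\epsilon>0$, depending only on $c,C,\beta'$. After this we take $r$ small, then $\Gamma$ as in Lemma \ref{ret}, and finally $Y$ close to $X$.

Every orbit of $W^u(p_Y)$ meets the interior of a disk in $\Sigma$ which is $C^1$-close to $D$, and this interior is admissible. Let $G_0$ be any nonempty open piece of it, over a set $\Omega\subset\R^k$. We must find a transverse homoclinic point in $G_0$. Put $G_j=R^j(G_0)$, and let $F^j:\Omega_j\to\R^k$ be the induced injective map. Each $\Omega_j$ has full measure in $\Omega$. For $y\in\Omega_j$, let $N_j(y)$ be the number of visits among $y,\dots,F^{j-1}(y)$, and let $T_j(y)$ be the sum of the corresponding times $\tau$.

\smallskip
{\em Almost every orbit spends little time in the plug.} By \eqref{sep} and Lemma \ref{ret}(a), successive visits are more than $N$ steps apart if $r$ is small. So $N_j\leq j/N+1$. By Lemma \ref{ret}(a) again, $B^{-j}F^j(y)$ stays within $Cr$ of $y$. Hence $F^j(\Omega_j)$ has volume at most $C|\det B|^j$. Since $F^j$ is injective, Lemma \ref{ret}(b) gives
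$$
\int_{\Omega_j}\exp(cT_j-CN_j-\epsilon j)\,dy\leq C.
$$
By the Borel--Cantelli lemma, there is $y\in\bigcap_j\Omega_j$ such that
\begin{equation}
\label{little}
cT_j(y)\leq CN_j(y)+2\epsilon j\quad\mbox{ for all large }j.
\end{equation}

\smallskip
{\em Some $G_j$ covers a ball of radius $r/2$.} Let $\rho_j>0$ be the largest radius of a ball centered at $F^j(y)$ and covered by $G_j$. Suppose that $\rho_j<r/2$ for all $j$. Then one of the two alternatives in Lemma \ref{ret}(c) applies at each step, and
$$
\log\rho_j\geq\log\rho_0+(j-N_j)\log\beta'-C(T_j+N_j).
$$
By \eqref{little}, the right-hand side tends to infinity if $1/N$ and $\epsilon$ were chosen small. This is a contradiction.

\smallskip
{\em Some $G_j$ covers a ball of radius $\delta$.} Suppose that $G_j$ covers a ball of radius $\rho\in[r/2,\delta]$, and follow this ball for $N_0$ steps. By \eqref{sep}, Lemma \ref{ret}(a) and the choice of $\delta$, there is at most one pair formed by a step and a center such that the image at this step comes within $r/10$ of this center. Up to that step the radius grows by the factor $\beta'$ each time. At that step we have a ball of radius at least $r/2$, and we replace it by a ball four times smaller at distance at least $r/4$ from the center. Then the growth resumes. Thus $G_{j+N_0}$ covers a ball of radius $(\beta')^{N_0}\rho/4\geq2\rho$. Repeating this proves the assertion.

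\smallskip
For $Y$ close to $X$, the stable manifold of $p_Y$ contains a disk in $\Sigma$ which is $C^1$-close to $W$. It is the graph of a function $z\mapsto y$ with Lipschitz constant less than $1/(2\Gamma)$. By the contraction principle, a lattice translate of it meets the $\Gamma$-Lipschitz graph $G_j$ over the ball of radius $\delta$, and the intersection is transverse. The preimage of this point in $G_0$ is the required homoclinic point.
\end{proof}

\medskip\noindent
{\em Density of the unstable manifold.} From now on $r$ is fixed.

\begin{lemma}
\label{unst}
For every $Y$ close to $X$ we have $\Lambda_Y=\cl(W^u(p_Y))$.
\end{lemma}

\begin{proof}
Since $\Lambda_Y$ is attracting, it contains $\cl(W^u(p_Y))$. For the converse take $x\in\Lambda_Y$. Its backward orbit either crosses $\Sigma$ infinitely often or eventually stays in $\B$.

\smallskip
{\em First case: infinitely many crossings.} The vertical bundle $E$ is invariant under $DX_s$. Give $TM/E$ the norm $(\delta t^2+|\delta y|^2/r^2)^{1/2}$, which is $|\delta w|$ over the column. At each crossing of $\Sigma$, the bundle $E$ is contracted by $\mu$ and the quotient is not contracted. In $\B$ we have \eqref{dom}. During the remaining time, which is at most one unit between crossings, $E$ is not expanded and the quotient is moved isometrically. Hence over $U^+$ the bundle $E$ is uniformly contracted and is dominated by the quotient.

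The usual cone criterion now gives a neighborhood $\mathcal N$ of $U^+$ with the following property. For every $\epsilon_2>0$, every $Y$ close enough to $X$, and all large $s$: if $\xi$ is a tangent vector at a point of $\mathcal N$ and $DY_s\xi\in E$, then the angle between $\xi$ and $E$ is less than $\epsilon_2$, and $|DY_s\xi|\leq e^{-c_rs}|\xi|$ for a fixed $c_r>0$. Fix $\epsilon_2$ so that $\epsilon_2\ell$ is much smaller than the distance from $U^+$ to $\partial\mathcal N$.

Let $\Delta$ be a small vertical disk centered at $x$. Take $s$ large with $x_s=Y_{-s}(x)\in\Sigma$. Inside $\mathcal N$ the disk $Y_{-s}(\Delta)$ is almost vertical, and its boundary is at very large intrinsic distance from $x_s$. The fiber through $x_s$ is convex. So we can lift to $Y_{-s}(\Delta)$ the straight segments which start at $z(x_s)$ and end in a fixed small neighborhood of this fiber. It follows that $Y_{-s}(\Delta)$ contains an almost vertical graph over that neighborhood.

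The fiber crosses $D$ at a point with $|y|<a<\beta a'$. Also, $W^u(p_Y)$ contains a $(k+1)$-disk which is $C^1$-close to the saturation of $D$ by a short interval of time. Hence the graph meets $W^u(p_Y)$, and so does $\Delta$. As $\Delta$ is arbitrarily small, $x\in\cl(W^u(p_Y))$.

\smallskip
{\em Second case: the backward orbit stays in $\B$.} The $\alpha$-limit set of $x$ is chain transitive. As $Y\to X$, the Hausdorff limits of such sets are chain transitive for $X$. By Lemma \ref{plug}(2) and \eqref{dom}, they are single singularities $(w,0)$. So, for $Y$ close to $X$, we may assume that the whole backward orbit of $x$ lies in a prescribed small neighborhood of a singularity $\sigma=(w,0)\in U$ of $X$. By the definition of $U$, the zero $w$ is not a source of $Z$.

By Lemma \ref{plug}(3), $W^s(\sigma)$ contains a whole fiber of the column in $\Sigma$. This fiber crosses $D$. Hence $W^s(\sigma)$ meets $W^u(p)$ transversally, and by invariance so does any local stable manifold $W^s_{loc}(\sigma)$. Fix a small one. Every disk sufficiently $C^0$-close to it meets $W^u(p_Y)$, if $Y$ is close to $X$.

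Write $T_\sigma M=E^-\oplus E^+$, where $E^-$ corresponds to the eigenvalues with negative real part. This splitting is dominated and $E^-$ is contracted, whether or not $\sigma$ is hyperbolic. Let $\Delta$ be a small disk centered at $x$ and parallel to $E^-$ in a chart. By the graph transform \cite{hps}, for large $s$ the disk $Y_{-s}(\Delta)$ contains a uniformly Lipschitz graph through $Y_{-s}(x)$ over a fixed ball of $E^-$. The orbits of its points approach that of $Y_{-s}(x)$ at a uniform exponential rate during the time $s$.

Let the prescribed neighborhood shrink to $\sigma$, and let $Y\to X$ and $s\to\infty$. Any uniform limit of these graphs consists of points converging exponentially to $\sigma$ under $X$, so it is $W^s_{loc}(\sigma)$. Therefore, for a small enough neighborhood, for $Y$ close to $X$ and for $s$ large, the graph meets $W^u(p_Y)$. Again $x\in\cl(W^u(p_Y))$.
\end{proof}

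\begin{proof}[Proof of Theorem \ref{thB}]
By Lemmas \ref{hom} and \ref{unst}, $\Lambda_Y$ is the homoclinic class of $p_Y$ for every $Y$ close to $X$, and it is nontrivial. So $\Lambda_X$ is a robustly transitive attractor containing $\sigma_1,\dots,\sigma_m$.

The suspension manifold is diffeomorphic to $M_f\times\R^{d-1}$, where $M_f$ is the mapping torus of $f:\T^{k+1}\to\T^{k+1}$. We only used $X$ on a neighborhood of the compact set formed by $U^+$ and the forward orbit of $W$. So we can cut $X$ off and regard it as a flow on a closed $n$-manifold.

Replacing $X$ in a tiny ball around $\sigma_i$ by any smooth germ with the same linear part is a $C^1$-small perturbation. So is smoothing $X$ elsewhere. This gives a $C^\infty$ flow with the prescribed germs.

Finally suppose that $k=2$, and take for $L$ the inverse of
$$
\begin{pmatrix}0&1&0\\0&1&1\\1&0&1\end{pmatrix}.
$$
The characteristic polynomial of this matrix is $x(x-1)^2-1$. It has one real root greater than $1$ and two complex roots inside the unit disk, so $L$ is allowed. This is one of the matrices of Cappell and Shaneson \cite{cs}. Surgery on the zero section of its mapping torus, with a suitable framing, produces the standard sphere $S^4$ \cite{ar}. Hence the complement of the zero section embeds in $\R^4$.

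The maps $f$ and $L$ are isotopic through diffeomorphisms fixing the origin. So the complement in $M_f$ of the orbit of the origin embeds in $\R^4$ as well. The compact set used above lies in the product of this complement with $\R^{d-1}$. Thus the whole construction takes place in $\R^n$, and hence in any $n$-manifold.
\end{proof}

\end{document}
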